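\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{Bridge Spheres and Common Perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two bridge spheres for a knot, each with at most $n$ bridges, have a common perturbation with at most $Cn^9$ bridges, where $C$ does not depend on the knot. The proof counts the saddles of a system of spheres obtained from one bridge sphere with respect to a Morse function for the other. We show that this count is polynomial in $n$ after twisting along tori, and that any number of twists can be undone at polynomial cost.
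\end{abstract}
\maketitle

\section{Introduction}

A bridge sphere for a knot can be perturbed by introducing a cancelling maximum and minimum. Birman \cite{Bi} proved, in the language of plats, that any two bridge spheres for the same knot become isotopic after enough perturbations; see also \cite{Ha,Zu}. Her theorem does not say how many are needed. For Heegaard splittings the corresponding question is the stabilization problem \cite[Problem 3.89]{Ki}. Rubinstein and Scharlemann \cite{RS} gave a linear bound for non-Haken manifolds, and a preprint of Johnson \cite{Jo} gives one in general. Those arguments raise the genus, which is not allowed for bridge spheres.

The results we know for bridge spheres point in the opposite direction. Ozawa and Takao \cite{OT} found a bridge sphere that is neither minimal nor perturbed, so the number of bridges may have to rise before it can fall. Johnson and Tomova \cite{JT} showed that exchanging the two sides of an $n$-bridge sphere of high distance requires $2n$ bridges. Jang \cite{Ja} found links with infinitely many $3$-bridge spheres. To our knowledge no upper bound depending only on the numbers of bridges, of any growth rate, has been available. Our main theorem gives one.

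\begin{thm}\label{main}
There is a constant $C$ with the following property. If $\Sigma$ and $\Sigma'$ are cooriented bridge spheres for a knot $K\subset S^3$, each with at most $n$ bridges, then they have a common perturbation with at most $Cn^9$ bridges.
\end{thm}

\begin{cor}\label{cor}
Two isotopic Morse embeddings of a knot, each with at most $n$ maxima, are joined by an isotopy during which there are never more than $Cn^9$ maxima.
\end{cor}

The method comes from Blair's work on tangle products \cite{Bl}, which builds on Schultens \cite{Sc}. Blair observes that a saddle of a punctured sphere can be removed at the price of a bounded number of new maxima. He also observes that the number of saddles is controlled by the number of punctures unless there is a long chain of what he calls standard saddles. He excludes such chains by assuming that the sphere is essential and that the bridge sphere has distance at least three.

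We can assume neither, so we keep the chains. We show that they all lie in a product $P\times S^1$, where $P$ is a planar surface of bounded complexity. The mapping class group of $P$ then acts on $(S^3,K)$ and shortens them. This gives the following substitute for Blair's structure theorem. Planar functions, their bridge spheres $\Sigma(F)$ and splitting systems are defined in Section \ref{prelim}.

\begin{thm}\label{struc}
Let $\Sigma$ and $\Sigma'$ be bridge spheres for $K$ with at most $n$ bridges. There are planar functions $F$ and $G$ with $\Sigma(F)=\Sigma$ and $\Sigma(G)=\Sigma'$, splitting systems $\cF$ for $F$ and $\cH$ for $G$, each with $O(n^3)$ spheres, and Dehn twists $\tau_1,\dots,\tau_k$ along tori disjoint from $K$, such that the following hold.
\begin{enumerate}
\item For some product $\psi$ of the $\tau_i^{\pm1}$, the system $\psi(\cH)$ can be isotoped to have $O(n^6)$ saddles with respect to $F$.
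\item Each $\tau_i(\cF)$ can be isotoped to have $O(n^8)$ saddles with respect to $F$.
\end{enumerate}
\end{thm}

There is no bound on the length of $\psi$ as a word. None is needed, because having a common perturbation of a given size is a transitive relation.

We also use untelescoping \cite{ST,HS2} and a sweepout argument in the manner of \cite{RS}. The cost of twisting a Heegaard splitting along a torus was studied by Derby-Talbot \cite{DT}.

\section{Preliminaries}\label{prelim}

Fix a knot $K\subset S^3$. Surfaces are transverse to $K$, and their points on $K$ are \textbf{punctures}. All isotopies and diffeomorphisms preserve $K$. A curve in a surface is \textbf{inessential} if it bounds an unpunctured disk there. In particular, a curve around one puncture is essential. The constants implied by $O(\cdot)$ are absolute.

Bridge spheres are cooriented and are considered up to isotopy. Since $K$ is connected, the perturbation of a bridge sphere is unique \cite{Bi,Zu}. Write $\Sigma\sim_N\Sigma'$ if $\Sigma$ and $\Sigma'$ have a common perturbation with at most $N$ bridges. By uniqueness, this is an equivalence relation on the bridge spheres with at most $N$ bridges. It is preserved by diffeomorphisms of $(S^3,K)$.

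\begin{defin}
A Morse function $F$ on $S^3$ is \textbf{planar} if it has no critical point on $K$, its restriction to $K$ is Morse, and every component of every regular level is a sphere. We write $m(F)$ for the number of local maxima of $F|_K$.
\end{defin}

The condition on levels is equivalent to $F$ having one more critical point of index $0$ than of index $1$. Hence it survives the birth or death of a pair of indices $0,1$ or $2,3$. A level of $F$ has at most $2m(F)$ punctures.

Rearrange the critical values of $F$ so that the points of index $0$ and $1$ and the minima of $K$ come before the points of index $2$ and $3$ and the maxima of $K$. The middle level is a bridge sphere $\Sigma(F)$ with $m(F)$ bridges. Every bridge sphere arises from a function with just two critical points. We use two standard properties of this construction; see \cite{La,Sc2} for Heegaard splittings and \cite{Zu} for the relative setting.
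\begin{enumerate}
\item[(A1)] $\Sigma(F)$ is well defined, and is unchanged when $F$ varies through planar functions. A birth or death of indices $0,1$ or $2,3$ does not change it. The birth of a maximum and a minimum on $K$ perturbs it.
\item[(A2)] If some level spheres of $F$ cut $S^3$ into pieces, the same construction gives a bridge sphere $\Sigma(F|_C)$ in each piece $C$, separating its top boundary from its bottom boundary. The sphere $\Sigma(F)$ is the amalgamation of these. It depends only on them, and perturbing one of them perturbs it.
\end{enumerate}

Take finitely many products $(S^2,\text{points})\times[0,1]$, each with a nonempty set of points, and finitely many balls, each containing one unknotted arc. Join them in the pattern of a tree by $1$-handles attached to the spheres $S^2\times\{1\}$ and to the boundaries of the balls. We call the result a \textbf{compression body} $C$. The spheres $S^2\times\{0\}$ form $\partial_-C$, and the remaining boundary sphere is $\partial_+C$. The arcs from the products are \textbf{vertical}, and the others are \textbf{bridge arcs}. The surface $\partial_-C$ is incompressible in the complement of the arcs.

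We need the genus zero case of the theorem that splittings of trivial arcs in a compression body are standard.

\begin{thm}[Hayashi--Shimokawa \cite{HS1}]\label{HS}
A bridge sphere for a compression body $C$ that separates $\partial_+C$ from $\partial_-C$ is obtained by perturbations from a sphere parallel to $\partial_+C$.
\end{thm}

\begin{defin}
A \textbf{splitting system} for a planar function $G$ is a finite union $\cS$ of punctured level spheres of $G$ such that each piece $C$ of $S^3$ cut along $\cS$ satisfies the following. It is a compression body, one of $\partial_\pm C$ is its top boundary and the other is its bottom boundary, and $G$ has one critical point on each bridge arc and none on the vertical arcs.
\end{defin}

The spheres of $\cS$ are cooriented by $G$. Each $\Sigma(G|_C)$ has as many punctures as $\partial_+C$, so it is parallel to $\partial_+C$ by Theorem \ref{HS}.

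Finally, we need a result about curves on planar surfaces.

\begin{thm}[Matou\v{s}ek--Sedgwick--Tancer--Wagner \cite{MSTW}]\label{untangle}
Let $\alpha$ and $\beta$ be systems of $p$ and $q$ disjoint proper arcs in a compact planar surface. There is a homeomorphism $\psi$ of the surface, fixing its boundary pointwise, such that $\psi(\alpha)$ crosses $\beta$ in $O(pq)$ points.
\end{thm}

\section{Removing Saddles}\label{remove}

Let $F$ be planar and let $\cS$ be a union of disjoint spheres in general position. The levels of $F$ give a singular foliation of $\cS$. A \textbf{saddle} $\sigma$ lies on a leaf that is a wedge of two circles. A neighborhood of this leaf is bounded by three level curves. Two of them, the \textbf{legs} $c_1$ and $c_2$, lie on one side of the level of $\sigma$, and the third, $c_3$, lies on the other. A \textbf{cap} is a disk in $\cS$, bounded by a level curve, on which $F$ has exactly one critical point. We will also allow $F|_{\cS}$ to have \textbf{rims}, that is, circles of transversally nondegenerate maxima or minima.

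The first lemma is the shrinking and lowering move of \cite{Sc,Bl}, written as a deformation of $F$. It has a mirror image for caps with a minimum.

\begin{lemma}\label{flatten}
Let $D$ be a cap with a maximum, and let $D_1$ be either of the disks that $\partial D$ bounds in its level sphere. Let $B$ be the ball bounded by $D\cup D_1$ on the upper side of $D_1$. Then $F$ can be deformed inside $B$ to a planar function $F'$ such that the following hold.
\begin{enumerate}
\item $\Sigma(F')$ is obtained from $\Sigma(F)$ by at most $|D\cap K|$ perturbations.
\item $F$ and $F'$ induce the same foliation of $\cS$.
\item After a thin collar of $\partial D$ is removed, $D$ is isotopic within $B$, in the complement of the rest of $\cS$, to a level disk of $F'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a=F(\partial D)$. Take a thin collar $D\times[0,1]\subset B$ with second coordinate $y$ and with $D=D\times\{1\}$. We can arrange that it misses the rest of $\cS$, that $F$ is independent of $y$ near $\partial D\times[0,1]$, and that $F$ has just one critical point on each slice $D\times\{y\}$. We can also arrange that these critical points and the points of $K$ form finitely many vertical segments, on each of which $F$ is strictly monotone.

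For small $\eta>0$ choose increasing diffeomorphisms $\theta_\lambda\le\mathrm{id}$ of $\mathbb{R}$, $0\le\lambda\le1$. We require that they fix $(-\infty,a+\eta]$, that $\theta_0=\mathrm{id}$, and that $\theta_1\circ F<a+2\eta$. For large $M$ put
\[
F_\lambda=\begin{cases}
F&\text{outside }B,\\
\min(F,\ \theta_\lambda\circ F+My)&\text{on the collar},\\
\theta_\lambda\circ F&\text{on the rest of }B,
\end{cases}
\]
and round the corners. Let $F'=F_1$.

On each slice, $F_\lambda$ is an increasing function of $F$. So new critical points of $F_\lambda$ or $F_\lambda|_K$ can occur only on the chosen segments. Along a segment, $\theta_\lambda\circ F+My$ increases with $y$. If $F$ also increases, nothing is born. If $F$ decreases, one maximum and one minimum are born. On $K$ this is a perturbation, and on the remaining segment it is a birth of indices $2,3$. This proves (1).

On $D$ we have $F'=F$, and on the other sheets of $\cS$ in $B$ we have $F'=\theta_1\circ F$. This proves (2). The level $F'=a+3\eta$ meets the collar in a disk, and this disk is the one required in (3).
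\end{proof}

\begin{lemma}\label{cancel}
Let $\sigma$ be a saddle. Each of the following can be achieved by a deformation of $F$ and an isotopy of $\cS$ that leave the other singular leaves unchanged.
\begin{enumerate}
\item If a leg of $\sigma$ bounds a cap $D$, then $\sigma$ can be removed at the cost of at most $|D\cap K|$ perturbations of $\Sigma(F)$.
\item If $c_3$ bounds an unpunctured cap, then $\sigma$ and the cap can be replaced by a rim isotopic to the legs, without changing $\Sigma(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry, assume that the cap has a maximum.

(1) Say the leg is $c_1$. Apply Lemma \ref{flatten} with $D_1$ the level disk that does not contain $c_2$, and replace the top of the cap by a level disk. The region between the legs just above $\sigma$ lies outside $B$ and contains nothing of $K\cup\cS$. Push the saddle up through this region to the height of the level disk. Tilting the disk now removes both of them.

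(2) The legs bound disjoint disks in their level sphere. One of the level disks bounded by $c_3$ lies over these two. Let $D_1$ be the other, and flatten the cap as before. Push the saddle up, again outside $B$, to the height of the flattened cap. Together they form a level annulus from which both legs descend. Bend this annulus into a rim.
\end{proof}

\begin{prop}\label{cost}
Let $F$ and $G$ be planar, and let $\cS$ be a splitting system for $G$ with $k$ spheres. If $F|_{\cS}$ is Morse with $s$ saddles, then
\[
\Sigma(F)\sim_N\Sigma(G)\qquad\text{for }N=m(F)+2m(G)(s+k).
\]
\end{prop}

\begin{proof}
The Reeb graph of a Morse function on a sphere is a tree. If there is a saddle, some trivalent vertex is adjacent to two leaves, so a leg of that saddle bounds a cap. By Lemma \ref{cancel}(1) we can therefore remove all the saddles, using at most $2m(G)s$ perturbations. Now $F$ has exactly two critical points on each sphere $S$ of $\cS$.

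Choose thin collars $S\times[-1,1]$, with $y$ increasing in the direction of the coorientation. As in Lemma \ref{flatten}, arrange that the critical points of the slices and the points of $K$ lie on vertical segments. Arrange also that $F$ is affine with nonzero slope on each segment.

Since every sphere separates $S^3$, there is a function $\chi$ that is locally constant off the collars and increases by $1$ across each collar. Take it to depend only on $y$ in the collars, with derivative a bump having a single maximum. Consider $F+c\chi$ as $c$ increases from $0$. New critical points occur only on the chosen segments, and at most one pair is born on each. On $K$ these births are perturbations, and there are at most $2m(G)k$ of them. The other births have indices $0,1$ or $2,3$.

For large $c$ we obtain a planar function $F^*$ with $m(F^*)\le N$, and $\Sigma(F^*)$ is a perturbation of $\Sigma(F)$. Each collar contains a level sphere of $F^*$ that is a graph over $S$ and has the same coorientation. After an isotopy, $\cS$ consists of level spheres of $F^*$. On each piece $C$, Theorem \ref{HS} shows that $\Sigma(F^*|_C)$ is a perturbation of $\Sigma(G|_C)$. By (A2), $\Sigma(F^*)$ is a perturbation of $\Sigma(G)$.
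\end{proof}

\section{The Saddle Structure of Splitting Systems}\label{structure}

In this section $\Sigma$ and $\Sigma'$ have at most $n$ bridges. A \textbf{meridian} of a splitting system is an essential curve in it that bounds an unpunctured disk in one of the pieces.

\begin{lemma}\label{thin}
There is a planar function $G$ with $\Sigma(G)=\Sigma'$ and a splitting system $\cH=\cH^+\sqcup\cH^-$ for $G$, with fewer than $4n$ spheres, such that the following hold. Every piece has $\partial_+$ in $\cH^+$ and $\partial_-$ in $\cH^-$, no piece is a product, and no sphere of $\cH^+$ has disjoint meridians on opposite sides.
\end{lemma}

\begin{proof}
This is untelescoping \cite{ST,HS2}. Begin with $\cH^+=\Sigma'$ and $\cH^-=\emptyset$. Suppose that $H\subset\cH^+$ has disjoint meridians on opposite sides. They are not isotopic, since $K$ is connected, so they cut $H$ into three punctured regions. Exchanging the order of the two corresponding handles replaces $H$ by new spheres, all punctured. Those that belong to $\cH^+$ have fewer punctures than $H$. Whenever a piece is a product, delete its two boundary spheres.

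These operations preserve the amalgamation. They reduce the list of puncture numbers of $\cH^+$, written in decreasing order and compared lexicographically, so the process ends.

The pieces are the vertices of a tree. At most $2n$ of them contain a bridge arc, and these include all the leaves. The others have valence at least three. Hence there are at most $4n$ pieces.
\end{proof}

Fix this $\cH$. It has at most $8n^2$ punctures, and all its meridians lie on $\cH^+$. Call a saddle a \textbf{turn} if its legs are essential and $c_3$ is inessential. The legs of a turn are isotopic to each other. Turns play the role of the standard saddles of \cite{Bl}.

\begin{lemma}\label{turns}
Let $F$ be a planar function with two critical points. After an isotopy of $\cH$, no turn has legs that are meridians.
\end{lemma}

\begin{proof}
We treat each $H\subset\cH^+$ separately, moving it within the union of its two adjacent pieces. A twice-punctured sphere has no meridians, so assume that $H$ has at least four punctures. Since neither piece is a product, each has a spine with at least one edge. Arrange that $F$ is nonconstant along such an edge in each piece.

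Sweep out the region between the spines by copies $H_u$ of $H$. Let $X$ be the set of $u$ for which some regular level curve of $F|_{H_u}$ is a meridian on the upper side. Define $Y$ in the same way for the lower side. Both sets are open. They are nonempty, because near a spine there is a level curve that encircles the chosen edge. They are disjoint by Lemma \ref{thin}, because distinct level curves are disjoint. So some $u_0$ lies in neither.

We may take the family $F|_{H_u}$ to be generic over a compact interval with one end in $X$ and the other in $Y$, and take $u_0$ in this interval. Then each level of $F|_{H_{u_0}}$ contains at most two points that are critical points or punctures, where a birth-death point counts twice.

Cover these levels by disjoint thin slabs with regular boundary. For generic $u$ near $u_0$, each slab contains at most two critical points or punctures of $H_u$, and there are none outside the slabs. Let $\sigma$ be a turn of $H_u$, and follow its legs away from $\sigma$. They cannot both run into the same critical point or puncture, since $H$ is a sphere. So one of them reaches the boundary of the slab. That leg is isotopic to a regular level curve of $H_{u_0}$, and hence it is not a meridian. Replace $H$ by $H_u$.
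\end{proof}

An \textbf{empty disk} is an unpunctured disk in a level sphere that meets $\cH$ exactly in its boundary. Its boundary is either inessential in $\cH$ or a meridian.

\begin{lemma}\label{rims}
There is a planar function $F$ with $\Sigma(F)=\Sigma$ such that, after an isotopy of $\cH$, the following hold.
\begin{enumerate}
\item The critical set of $F|_{\cH}$ consists of $O(n^2)$ nondegenerate points and some number of rims.
\item Every rim is essential and is not a meridian.
\item $F$ has $O(n^2)$ critical points.
\end{enumerate}
\end{lemma}

\begin{proof}
Start from Lemma \ref{turns}. As long as some leg bounds an unpunctured cap, remove the saddle by Lemma \ref{cancel}(1). This changes neither $\Sigma(F)$ nor the isotopy classes of the three curves of any remaining saddle.

When this is no longer possible, an unpunctured disk in $\cH$ bounded by a level curve contains no saddle. Otherwise, a saddle farthest from the boundary in the Reeb tree of the disk would have a leg bounding an unpunctured cap. So every saddle either has three essential curves, or is a turn for which $c_3$ bounds an unpunctured cap. Replace all turns by rims, using Lemma \ref{cancel}(2). This gives (2).

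The remaining saddles lie in disjoint essential pairs of pants in $\cH-K$, so there are at most $8n^2$ of them. Rims contribute nothing to the Euler characteristic. So on each sphere the isolated extrema outnumber the saddles by two. This gives (1).

For (3), let $T$ be the Reeb tree of $F$, and let $T_0\subset T$ be the image of $K\cup\cH$. It is a subtree. A leaf of $T_0$ is the image of local extrema of $F$ on $K\cup\cH$. These cannot all be rims, for then an innermost curve in a nearby level sphere would bound an empty disk, contrary to (2). So $T_0$ has $O(n^2)$ leaves.

The components of $T-T_0$ correspond to balls disjoint from $K\cup\cH$. In each of them, cancel pairs of indices $0,1$ and $2,3$, starting from the leaves. A branch attached at a trivalent vertex disappears together with that vertex: since $K\cup\cH$ passes through the singular level, the branch starts on the side where there are two spheres. A branch that continues a leaf of $T_0$ is reduced to a single extremum. Now $T$ has $O(n^2)$ leaves, and hence $O(n^2)$ vertices. By (A1), $\Sigma(F)$ is unchanged.
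\end{proof}

Fix this $F$. An \textbf{event} is a critical point of $F$ or of $F|_K$, an isolated critical point of $F|_{\cH}$, or a puncture of $\cH$. There are $O(n^2)$ events. We may assume that their heights are distinct and differ from the heights of the rims.

Cutting $\cH$ along the leaves that contain events leaves $O(n^2)$ annuli, which we call \textbf{chains}. A chain without rims meets each level in at most one curve. By Lemma \ref{rims}(2),
\begin{equation}\label{star}
\text{no level curve of a chain containing a rim bounds an empty disk.}
\end{equation}

Enclose the level of each event in a thin \textbf{event slab} containing no rim and no other event. Let $\cL$ be the union of the $O(n^2)$ levels that bound these slabs. The regions between event slabs are \textbf{plain slabs}.

\begin{lemma}\label{bundle}
After an isotopy of $\cH$, there is a submanifold $W=P\times S^1$ of $S^3-K$ with the following properties.
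\begin{enumerate}
\item $P$ is a planar surface, possibly disconnected. It is made of $O(n^4)$ rectangles, glued along a system $\beta$ of $O(n^4)$ arcs in their horizontal sides. The function $F|_W$ is pulled back from a function on $P$ that is the vertical coordinate on each rectangle.
\item $\cH\cap W=\alpha\times S^1$, where $\alpha$ consists of $O(n^2)$ disjoint proper arcs. Outside $W$, the function $F|_{\cH}$ has $O(n^2)$ critical points and no rims.
\item $\cL\cap W=\mu\times S^1$, where $\mu$ is disjoint from $\beta$ and consists of at most one horizontal arc in each rectangle.
\end{enumerate}
\end{lemma}

\begin{proof}
We first group the curves in one level of $\cL$. The curves of $\cH$ cut the level into regions. Call a region a \textbf{gap} if it is an unpunctured annulus. A \textbf{class} is a maximal sequence of curves joined by gaps. At most $2n$ regions are punctured. By \eqref{star}, only $O(n^2)$ regions are empty disks. The graph dual to the curves is a forest, so the regions with three or more boundary curves are no more numerous than the disk regions. Thus $O(n^2)$ regions fail to be gaps, and there are $O(n^2)$ classes in each level.

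Next we straighten $\cH$ in a component $S^2\times I$ of a plain slab. Here $\cH$ consists of annuli. Choose the product structure so that $K$ and the annuli without rims are vertical. Removing them leaves products $Q\times I$.

Each remaining annulus is incompressible in its $Q\times I$. Otherwise one of its level curves would bound a disk in a level of $Q\times I$, and an innermost curve in that disk would contradict \eqref{star}. By \cite[Section 3]{Wa}, each of these annuli is isotopic to a vertical annulus or is parallel into $Q\times\partial I$. In the second case, any annuli inside the parallelism are also incompressible, so the two ends lie in the same class. Isotope $\cH$, fixing $\cH\cap\cL$, so that the annuli of the first kind have no critical points. Arrange that each annulus of the second kind has one rim and lies in a thin collar over the gaps of its class.

Now we build $W$ from blocks of the form $(\text{rectangle})\times S^1$. For each class, take a level annulus containing its curves and gaps, and thicken it vertically. These \textbf{class blocks} contain all the rims.

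Call a component of $\cH$ in a slab a \textbf{passing annulus} if it runs from bottom to top and contains no event. Group the passing annuli into maximal families in which consecutive members cobound a product $(\text{level annulus})\times I$ that misses $K$ and contains no event. Each family begins in one class and ends in one class. In a plain slab, the passing annuli that begin in a given class form a single family. The same holds in an event slab, except that the one event may break a class at a bounded number of curves or gaps. So there are $O(n^4)$ families in all. Thicken each family to a block joining the two class blocks at its ends.

Let $W$ be the union of the blocks. It is fibered by level circles, and we can choose the fibers so that $\cH\cap W$ is a union of them. Let $P$ be the base. If $P$ contained a one-sided curve, its preimage would be a Klein bottle embedded in $S^3$. If $P$ contained two curves crossing once, a curve in the torus over the first would cross the torus over the second once. Both are impossible. So $P$ is planar and the bundle is trivial.

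Properties (1) and (3) follow from the construction. The part of $\cH$ outside $W$ consists of the components in event slabs that contain an event. There are $O(n^2)$ of these, each with at most three boundary curves, so $\alpha$ has $O(n^2)$ endpoints. It has no closed components, since $\cH$ contains no torus. This proves (2).
\end{proof}

\textbf{Proof of Theorem \ref{struc}}

\begin{proof}
Take $F$, $G$, $\cH$ and $W$ as above. Let $\cF$ be the union of the punctured spheres in $\cL$. Each level has at most $n$ of them, so $\cF$ has $O(n^3)$ spheres. Each piece of $S^3$ cut along $\cF$ is a component of a slab, with its unpunctured boundary spheres filled in by balls disjoint from $K$. That component contains at most one critical point of $F$ or $F|_K$. Hence $\cF$ is a splitting system for $F$.

A diffeomorphism of $P$ that is the identity near $\partial P$ acts on $P\times S^1$, and extends by the identity to a diffeomorphism of $(S^3,K)$. We use the same name for both. A Dehn twist about a curve of $P$ becomes a Dehn twist along a torus.

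We count saddles as follows. Suppose that $q$ disjoint arcs in $P$ cross $\beta$ in $x$ points. They are cut into $q+x$ segments, each lying in a rectangle. These can be drawn so that the height has a bounded number of critical points on each. Every critical point gives a rim on the annuli over the arcs, and a small isotopy turns a rim into one extremum and one saddle. So these annuli can be given $O(q+x)$ saddles.

Apply Theorem \ref{untangle} in each component of $P$. We obtain $\psi$ such that $\psi(\alpha)$ crosses $\beta$ in $O(n^2\cdot n^4)$ points. By Lemma \ref{bundle}(2) and the count just made, $\psi(\cH)$ can be isotoped to have $O(n^6)$ saddles.

We now choose the twists. Cut a component of $P$ along some of the arcs of $\beta$ to obtain a disk, in which the rectangles are arranged as a tree. Choose a base point on one boundary curve of the component. Within the disk, join it to each of the other boundary curves by arcs that are otherwise disjoint and that pass through each rectangle at most once.

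The mapping class group of the component, relative to its boundary, is a pure braid group times a free abelian group. It is generated by the twists about the boundary curves, together with Artin's twists about the curves that enclose two boundary curves and the arcs joining them \cite[Chapter 9]{FM}. Let $\tau_1,\dots,\tau_k$ be all these twists, over all components. Up to isotopy, $\psi$ is a product of the $\tau_i^{\pm1}$. This proves (1).

The curve of $\tau_i$ crosses each arc of $\beta\cup\mu$ a bounded number of times. So it crosses each of $\beta$ and $\mu$ in $O(n^4)$ points, and $\tau_i(\mu)$ crosses $\beta$ in $O(n^8)$ points. Thus $\tau_i(\cF)\cap W$ can be given $O(n^8)$ saddles. Outside $W$, the system $\tau_i(\cF)$ consists of level planar surfaces with $O(n^4)$ boundary curves in all. A small isotopy makes $F$ Morse on each of them, with no more saddles than boundary curves. This proves (2).
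\end{proof}

\section{Common Perturbations}\label{final}

\textbf{Proof of Theorem \ref{main}}

\begin{proof}
Use the notation of Theorem \ref{struc}. The system $\tau_i(\cF)$ is a splitting system for $F\circ\tau_i^{-1}$, whose bridge sphere is $\tau_i(\Sigma)$. Likewise, $\psi(\cH)$ is a splitting system for $G\circ\psi^{-1}$, whose bridge sphere is $\psi(\Sigma')$. All these functions have at most $n$ maxima on $K$. By Proposition \ref{cost} there is an $N=O(n^9)$ such that
\[
\Sigma\sim_N\tau_i(\Sigma)\quad\text{for every }i,\qquad\text{and}\qquad\Sigma\sim_N\psi(\Sigma').
\]

The relation $\sim_N$ is an equivalence relation preserved by diffeomorphisms. So the diffeomorphisms $g$ of $(S^3,K)$ with $\Sigma\sim_N g(\Sigma)$ form a group. This group contains every $\tau_i$, and hence it contains $\psi$. Therefore
\[
\psi(\Sigma)\sim_N\Sigma\sim_N\psi(\Sigma').
\]
Applying $\psi^{-1}$ gives $\Sigma\sim_N\Sigma'$.
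\end{proof}

\textbf{Proof of Corollary \ref{cor}}

\begin{proof}
Raise the maxima and lower the minima of each embedding to reach a bridge position, without creating critical points. An ambient isotopy between the two embeddings identifies their bridge spheres with two bridge spheres for a single knot. By Theorem \ref{main}, these become isotopic after perturbing to at most $Cn^9$ bridges. Viewed with the sphere held fixed, that isotopy moves the knot through bridge positions with the same number of maxima.
\end{proof}

\begin{rmk}
The exponent $9$ comes from coarse counts in Section \ref{structure}, and we do not expect it to be optimal. By \cite{JT}, the bound in Theorem \ref{main} cannot be smaller than $2n$. We do not know whether a linear bound holds.
\end{rmk}

\end{document}
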